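\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{a4wide}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cY}{\mathcal Y}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}

\title[The sharp linear law]{The sharp linear law for the singular set of minimizing harmonic maps in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

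\begin{document}

\begin{abstract}
Let $u$ be a minimizing harmonic map with trace $\vp$, from a bounded Lipschitz domain $\Omega\subset\R^n$, $n\ge3$, with connected boundary, into a closed manifold $\cN$.
\begin{enumerate}
\item If $\pi_1(\cN)$ is finite, we show that
\[
\cH^{n-3}(\sing u)\le C\int_{\partial\Omega}|\nabla\vp|^2\,d\cH^{n-1}.
\]
This answers a question of Mazowiecka, Mi\'skiewicz and Schikorra. The right-hand side can be replaced by $[\vp]_{W^{s,p}}^p$ in the whole optimal range $0<s\le1$, $sp\ge2$, and even by a gap potential that ignores small oscillations of $\vp$.
\item For $\cN=\Sp^2$, the singular set of a unique minimizer is stable under $W^{1,2}$-perturbations of $\vp$.
\item The linear law fails for a metric on $\mathbb T^3\#\mathbb T^3$.
\end{enumerate}
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge3$, be a bounded domain and let $\cN\subset\R^N$ be a smooth, closed, connected manifold. We consider maps that minimize
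\[
\int_\Omega|\nabla u|^2\,dx\quad\text{in the class of $u\in W^{1,2}(\Omega,\cN)$ with a given trace $\vp$,}
\]
and ask which norms of $\vp$ control the set $\sing u\subset\Omega$ of interior singular points.

For $n=3$ and $\cN=\Sp^2$, Almgren and Lieb \cite{AL} bounded the number of singular points by $C\int_{\partial\Omega}|\nabla\vp|^2$. Mazowiecka, Mi\'skiewicz and Schikorra carried this linear law to higher dimensions, first for $\Sp^2$ in \cite{MMS19} and then in the following form, which is the strongest one known to us.

\begin{theorem}[{\cite[Theorem 1.2]{MMS24}}]\label{th:old}
Let $\Omega$ be smooth, let $\pi_1(\cN)$ be finite, and let $s\in(\frac12,1]$, $sp=n-1$. Then every minimizer satisfies $\cH^{n-3}(\sing u)\le C[\vp]^p_{W^{s,p}(\partial\Omega)}$.
\end{theorem}

Here $[\vp]_{W^{1,p}}=\|\nabla\vp\|_{L^p}$. For $s=1$ the boundary must be understood to be connected, see Theorem~\ref{th:sharp}(2).

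For $n\ge4$ the two sides of this estimate scale differently. Moreover, the right-hand side is infinite for the model minimizer $(y,z)\mapsto y/|y|$, $y\in\R^3$, on the unit ball. The introductions of both \cite{MMS19} and \cite{MMS24} ask whether the exponent $n-1$ can be lowered to the scale-invariant value $2$. We show that it can. We also remove the restriction $s>\frac12$ and the smoothness of $\Omega$.

\begin{theorem}[Linear law]\label{th:linear}
Let $\Omega\subset\R^n$, $n\ge3$, be a bounded Lipschitz domain and let $\pi_1(\cN)$ be finite. Let $s\in(0,1]$ and $p<\infty$ satisfy $sp\ge2$. If $s=1$, assume that $\partial\Omega$ is connected. Then every minimizer $u\in W^{1,2}(\Omega,\cN)$ with trace $\vp$ satisfies
\begin{equation}\label{eq:linear}
\cH^{n-3}(\sing u)\le C(\Omega,\cN,s,p)\,[\vp]^p_{W^{s,p}(\partial\Omega)} .
\end{equation}
\end{theorem}

All these inequalities follow from one estimate in terms of the \emph{gap potential}
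\[
G_{\gamma,\delta}(\vp;\Sigma)=\iint_{\{(x,y)\in\Sigma\times\Sigma\,:\,|\vp(x)-\vp(y)|>\delta\}}
\frac{d\cH^{n-1}(x)\,d\cH^{n-1}(y)}{|x-y|^{n-1+\gamma}} .
\]
Bourgain, Brezis and Nguyen \cite{BBN} used such a quantity to estimate the topological degree. Write $d(x)=\dist(x,\partial\Omega)$.

\begin{theorem}[Linear law with a gap potential]\label{th:gap}
Let $\pi_1(\cN)$ be finite. Suppose that $\Omega$ is Lipschitz and $1<\gamma\le2$, or that $\Omega$ is $C^1$ and $1<\gamma<\infty$. There are $\delta,C>0$, depending only on $\Omega,\cN,\gamma$, with the following property. For every minimizer $u$ with trace $\vp$, the set $\sing u$ is covered by balls $B_{r_i}(x_i)$ with $x_i\in\Omega$, $r_i=d(x_i)/4$ and
\begin{equation}\label{eq:cover}
\sum_i r_i^{\,n-1-\gamma}\le C\,G_{\gamma,\delta}(\vp;\partial\Omega).
\end{equation}
Consequently,
\begin{equation}\label{eq:weighted}
\int_{\sing u}d(x)^{2-\gamma}\,d\cH^{n-3}(x)\le C\,G_{\gamma,\delta}(\vp;\partial\Omega).
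\end{equation}
\end{theorem}

The papers \cite{MMS19,MMS24} also suggest that each stratum of the singular set might be governed by its own boundary norm. This holds for the quantitative strata. Let $S^k_\eps(u)$ be the set of $x\in\Omega$ such that $\fint_{B_1}|u(x+ry)-\Phi(y)|^2\,dy\ge\eps$ for all $0<r<d(x)/3$ and all $0$-homogeneous maps $\Phi$ that are invariant along a $(k+1)$-plane.

\begin{corollary}\label{co:strata}
Let $\Omega$ be a $C^1$ domain with connected boundary, let $\pi_1(\cN)$ be finite and let $0\le k\le n-3$. Then every minimizer satisfies
\[
\cH^k\big(S^k_\eps(u)\big)\le C(\Omega,\cN,\eps)\int_{\partial\Omega}|\nabla\vp|^{n-1-k}\,d\cH^{n-1}.
\]
\end{corollary}

We make no claim about the measure of the classical strata of dimension below $n-3$.

The exponent can also be lowered in the stability theorem of Hardt and Lin \cite{HL89}. That theorem was known for $W^{1,n-1}$-perturbations \cite{MMS19,MMS24}; for $n=3$ see also \cite{Li}. As in \cite{MMS19}, let $d_W(\mu,\nu)$ be the supremum of $\int h\,d(\mu-\nu)$ over all $h$ with $|h|\le1$ and $|\nabla h|\le1$.

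\begin{theorem}[Stability]\label{th:stab}
Let $\Omega\subset\R^n$, $n\ge3$, be a bounded Lipschitz domain, and let $s\in(\frac12,1]$, $p<\infty$, $sp\ge2$. Suppose that $\vp\in W^{s,p}(\partial\Omega,\Sp^2)$ has exactly one minimizer $u$. If $u_k\colon\Omega\to\Sp^2$ are minimizers whose traces converge to $\vp$ in $W^{s,p}(\partial\Omega)$, then
\[
d_W\big(\cH^{n-3}\llcorner\sing u_k,\ \cH^{n-3}\llcorner\sing u\big)\longrightarrow0 .
\]
\end{theorem}

The assumptions of Theorem~\ref{th:linear} on $sp$, on the connectedness of $\partial\Omega$ and on $\pi_1(\cN)$ cannot be dropped.

\begin{theorem}[Sharpness]\label{th:sharp}\hfill
\begin{enumerate}
\item If $n\ge3$, $s\in(0,1]$, $p\ge1$ and $sp<2$, then \eqref{eq:linear} fails for $\Omega=B^n$ and $\cN=\Sp^2$.
\item There are a smooth bounded domain $\Omega\subset\R^3$ and a locally constant map $\vp\colon\partial\Omega\to\Sp^2$ that has a singular minimizer.
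\item There is a metric on $\cN=\mathbb T^3\#\mathbb T^3$ such that, for every $n\ge3$, there are minimizers $u_k$ on $\Omega=B^3\times B^{n-3}$ with traces $\vp_k$ and
\[
\int_{\partial\Omega}|\nabla\vp_k|^2\le Ck^2,\qquad \cH^{n-3}(\sing u_k)\ge k^3/C\qquad(k=1,2,\dots).
\]
\end{enumerate}
\end{theorem}

As in \cite{MMS19,MMS24}, the interior input is the measure bound of Naber and Valtorta \cite{NV}. We also keep the idea of \cite{AL} of reducing to constant boundary data by compactness. Their analysis of hot spots and their covering lemma are replaced by three other ingredients.

The first is an energy estimate near the boundary that needs no bound on the $W^{1/2,2}$-norm of $\vp$ (Theorem~\ref{th:bound}). It compares the distance from $u$ to the harmonic extension of $\vp$ with the variance of $\vp$ under harmonic measure.

The second concerns constant data on a Lipschitz graph, where the usual boundary monotonicity formula is not available. We show that the normal derivative is square integrable, and that singular points near the boundary force it to concentrate (Section~\ref{s:constant}).

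The third is a summation over a tree of boundary cubes (Section~\ref{s:law}). Our criterion for a cube to be good involves an exponent $q<\gamma$, so the contributions of different scales form a geometric series.

\medskip
\textbf{Notation.}
We write $x=(x',x_n)$. The letter $Q$ denotes a cube in $\R^{n-1}$, $\ell(Q)$ is its side, and $\lambda Q$ is the concentric cube of side $\lambda\ell(Q)$. For an $M$-Lipschitz function $g\colon\R^{n-1}\to\R$ we put
\[
D_g=\{x_n>g(x')\},\qquad \wh Q=\{x:\ x'\in \operatorname{int}Q,\ 0<x_n-g(x')<\ell(Q)\},
\]
and call $\wh Q$ a \emph{box}. Traces on $\partial D_g$ are regarded as functions of $x'$. We set $f_Q=\fint_Qf$ and $\osc(f;Q)=\fint_Q\fint_Q|f(x)-f(y)|\,dx\,dy$. A \emph{minimizer} in a bounded open set $O$ is a $W^{1,2}$ map $u$ that minimizes the energy among maps $v$ with the same target and $v-u\in W^{1,2}_0(O)$. Constants may depend on $n$, $M$ and $\cN$. Outside Section~\ref{ss:torus}, $\pi_1(\cN)$ is finite.

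\section{The extension property and interior estimates}

Let $\pi\colon\cM\to\cN$ be the Riemannian universal cover. It is compact, and we embed it isometrically in $\R^N$, enlarging $N$ if necessary. A $W^{1,2}$ map from a ball or a box into $\cN$ has a $W^{1,2}$ lift, unique up to a deck transformation \cite{BC}. The lift has the same energy density. The lift of a minimizer is a minimizer with the same singular set.

In Sections 2--5 minimizers take values in $\cM$. We fix a map $\Pi\in C_c^\infty(\R^N,\R^N)$ that is the nearest point projection onto $\cM$ near $\cM$.

\subsection{The extension property}

We use the projection method of \cite{HKL,HL87} in the following form.

\begin{lemma}\label{la:proj}
Let $O$ be bounded and open, let $v\in W^{1,2}(O,\R^N)$ with $|v|\le R_0$, and let $E\subset O$ be measurable. There is $w\in W^{1,2}(O,\cM)$ with
\[
|w-v|\le C\dist(v,\cM),\qquad \int_E|\nabla w|^2\le C\int_E|\nabla v|^2,\qquad C=C(\cM,R_0).
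\]
\end{lemma}

\begin{proof}
Since $\cM$ is simply connected, \cite[Lemma 6.1 and the proof of Theorem 6.2]{HL87} provide singular retractions $P_a$ onto $\cM$, indexed by $a$ in a small ball. They are uniformly Lipschitz near $\cM$ and satisfy $\sup_{|y|\le R_0}\fint|\nabla P_a(y)|^2\,da\le C$. For almost every $a$ we have $P_a\circ v\in W^{1,2}$. Average $\int_E|\nabla(P_a\circ v)|^2$ over $a$ and take $w=P_a\circ v$ for a suitable $a$.
\end{proof}

If $u$ is $\cM$-valued and $v-u\in W_0^{1,2}(O)$, then $|w-u|\le C|v-u|$, so $w-u\in W^{1,2}_0(O)$. Taking $E=\{v\ne u\}$, we see that a minimizer $u$ satisfies
\begin{equation}\label{eq:qm}
\int_{\{v\neq u\}}|\nabla u|^2\le C\int_{\{v\ne u\}}|\nabla v|^2
\end{equation}
whenever $v-u\in W_0^{1,2}(O)$ and $v$ has values in the convex hull of $\cM$.

\begin{corollary}\label{co:approx}
Let $O$ be bounded and open.
\begin{enumerate}
\item Suppose that $v_k$ are uniformly bounded and converge in $W^{1,2}(O,\R^N)$ to an $\cM$-valued map $v$. Then there are $\cM$-valued maps $w_k\to v$ in $W^{1,2}(O)$ with $|w_k-v_k|\le C\dist(v_k,\cM)$.
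\item Suppose that $u\in W^{1,2}(O,\cM)$ is, on every open set $O'\Subset O$, a strong $W^{1,2}$ limit of minimizers $u_k$. Then $u$ is a minimizer in $O$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) We have $\Pi(v_k)\to v$ in $W^{1,2}$, and the measure of $E_k=\{\Pi(v_k)\notin\cM\}$ tends to zero. Apply Lemma~\ref{la:proj} to $\Pi(v_k)$ and $E_k$.

(2) Let $v$ be a competitor. Approximating $v-u$ by uniformly bounded test functions and using (1), we may assume that $v-u$ has compact support in some $O'\Subset O$. Now (1), applied to $u_k+v-u$, gives competitors for $u_k$ in $O'$ that converge to $v$. Pass to the limit in the energy inequality.
\end{proof}

\subsection{Interior estimates}

We recall the iteration lemma \cite[Chapter V, Lemma 3.1]{Gia}. Let $Y\ge0$ be bounded on $[a,b]$ and let $\vartheta<1$. If $Y(r)\le\vartheta Y(\rho)+A(\rho-r)^{-2}+B$ for all $a\le r<\rho\le b$, then $Y(a)\le C(\vartheta)\big(A(b-a)^{-2}+B\big)$.

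Use \eqref{eq:qm} with $v=u-\zeta(u-a)$, where $\zeta$ is a cutoff function and $a$ lies in the convex hull of $\cM$. Hole filling and the iteration lemma give the Caccioppoli inequality and the universal bound of \cite{HKL}:
\begin{equation}\label{eq:cacc}
\int_{B_r(x)}|\nabla u|^2\le Cr^{-2}\int_{B_{2r}(x)}|u-a|^2\le Cr^{n-2}\qquad\text{if }B_{2r}(x)\subset O.
\end{equation}
Hence the following known results need no energy assumption. By lifting, they also apply to $\cN$-valued minimizers.

\begin{theorem}\label{th:interior}
Let $u$ and $u_k$ be minimizers in $O$.
\begin{enumerate}
\item \textup{(\cite{SU82,Sim})} There is $\eps_*>0$ with the following property. If $B_{4r}(x)\subset O$, $a\in\R^N$ and $e=\fint_{B_{4r}(x)}|u-a|^2\le\eps_*$, then $u$ is smooth in $B_r(x)$ and $|u-a|^2\le Ce$ there.
\item \textup{(\cite{Luc,Sim})} A subsequence of $u_k$ converges strongly in $W^{1,2}_{loc}(O)$ to a locally minimizing map. Near each regular point of the limit, these maps are eventually smooth and converge uniformly.
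\item \textup{(\cite[Theorems 1.4 and 1.6]{NV})} If $B_{4r}(x)\subset O$, then
\[
\cH^{n-3}(\sing u\cap B_r(x))\le Cr^{n-3},\qquad \cH^k(S^k_\eps(u)\cap B_r(x))\le C(\eps)r^k .
\]
\end{enumerate}
\end{theorem}

\section{Gap potentials}

The first lemma is standard; for $s=1$ the argument is that of \cite{Ng}.

\begin{lemma}\label{la:sob}
Let $\Omega$ be Lipschitz, $s\in(0,1]$ and $sp\ge\gamma>1$. If $s=1$, let $\partial\Omega$ be connected. Then $G_{\gamma,\delta}(\vp;\partial\Omega)\le C(\Omega,s,p,\gamma)\,\delta^{-p}[\vp]^p_{W^{s,p}(\partial\Omega)}$.
\end{lemma}

\begin{proof}
As $\Omega$ is bounded, we may assume $\gamma=sp$. For $s<1$ the claim is Chebyshev's inequality. For $s=1$, the Poincar\'e inequality on $\partial\Omega$ gives
\begin{equation}\label{eq:pointwise}
|\vp(x)-\vp(y)|\le|x-y|\,(\Gamma(x)+\Gamma(y))\quad\text{for a.e. }x,y,
\end{equation}
where $\Gamma$ is a constant multiple of the maximal function of $|\nabla\vp|$. If the left-hand side exceeds $\delta$, then $|x-y|>\delta/(2\Gamma(x))$ or $|x-y|>\delta/(2\Gamma(y))$. Hence, for every nonincreasing function $b$ with values in $[0,1]$,
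\begin{equation}\label{eq:maximal}
\iint_{|\vp(x)-\vp(y)|>\delta}\frac{b(|x-y|)}{|x-y|^{n-1+p}}
\le C\delta^{-p}\int_{\partial\Omega}\Gamma^p\,b\Big(\frac{\delta}{2\Gamma}\Big).
\end{equation}
Take $b=1$ and use the maximal theorem.
\end{proof}

Next, the gap potential of a map controls the oscillation of its lift. We restrict to lines, as in \cite{MVS}, and use a continuity argument familiar from lifting in BMO; compare \cite{BN}.

\begin{lemma}\label{la:lift}
For every $f\in W^{1/2,2}(Q,\cM)$ and every $\delta>0$,
\[
\osc(f;Q)\le C\big(\delta+\ell(Q)^{2-n}G_{1,\delta}(\pi\circ f;Q)\big).
\]
\end{lemma}

\begin{proof}
First let $I$ be an interval and $f\in W^{1/2,2}(I,\cM)$. Put
\[
\mathsf b(I)=\delta+\iint_{\{(t,t')\in I^2\,:\,|\pi f(t)-\pi f(t')|>\delta\}}\frac{dt\,dt'}{|t-t'|^2}.
\]
Clearly $\osc(\pi\circ f;J)\le C\mathsf b(I)$ for each interval $J\subset I$. Let $\mu(r)$ be the supremum of $\osc(f;J)$ over intervals $J\subset I$ with $|J|\le r$. Since $\osc(f;J)\le[f]_{W^{1/2,2}(J)}$, the function $\mu$ is continuous and $\mu(0+)=0$.

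Because $\pi$ is a local isometry and $\cM$ is compact,
\[
|y-y'|\le C|\pi(y)-\pi(y')|+C|y-y'|^2\qquad\text{for all }y,y'\in\cM .
\]
With the John--Nirenberg inequality this gives $\mu(r)\le C_1\mathsf b(I)+C_1\mu(r)^2$. If $\mathsf b(I)<1/(4C_1^2)$, then $\mu$ never reaches the value $1/(2C_1)$, and so $\mu\le2C_1\mathsf b(I)$. Otherwise we use that $f$ is bounded. In both cases $\osc(f;I)\le C\mathsf b(I)$.

Now let $\ell(Q)=1$, which suffices by scaling. Lebesgue measure on pairs of points of $\R^{n-1}$ equals $c\,|t-t'|^{n-2}\,dt\,dt'\,dL$, where $dL$ is the invariant measure on lines and $t,t'\in L$. Therefore $f\in W^{1/2,2}(L\cap Q)$ for almost every line $L$ meeting $Q$. Integrating over these lines,
\[
\osc(f;Q)\le C\int\osc(f;L\cap Q)\,dL\le C\int \mathsf b(L\cap Q)\,dL\le C\big(\delta+G_{1,\delta}(\pi\circ f;Q)\big).\qedhere
\]
\end{proof}

\section{Uniform boundedness and strong convergence near the boundary}

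Let $T=(-8,8)^{n-1}$. Fix $R=R(n,M)\ge8$ such that the graph over $T$ of every $M$-Lipschitz function $g$ with $g(0)=0$ lies in $B_{R/2}$.

\subsection{Uniform boundedness}

Let $g(0)=0$ and $D=D_g$, and let $u$ be a minimizer in $D\cap B_R$ with trace $f$. A gap potential cannot bound the energy of $u$, because it does not see fast oscillations of small amplitude. We will bound the energy on the set where $u$ is far from the harmonic extension of its trace.

Choose a cutoff function $\chi\in C_c^\infty(T,[0,1])$ with $\chi=1$ on $(-6,6)^{n-1}$, and put $F=f_T+\chi(f-f_T)$. With $\omega^x$ the harmonic measure of $D$, define
\[
U(x)=\int F\,d\omega^x,\qquad V(x)=\int|F|^2\,d\omega^x-|U(x)|^2=\min_{a\in\R^N}\int|F-a|^2\,d\omega^x .
\]
The variance $V$ is the quantity that appears in Garsia's norm on BMO.

We use two classical facts. Let $\Lambda\ge2$ and let $x$ belong to
\[
W_Q=\{x:\ x'\in Q,\ \ell(Q)/2<x_n-g(x')\le\ell(Q)\}.
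\]
By boundary H\"older continuity, $\omega^x(\R^{n-1}\setminus\Lambda Q)\le C\Lambda^{-\alpha}$ for some $\alpha=\alpha(n,M)>0$. By Dahlberg's theorem \cite{Dah}, $\omega^x$ has a density whose norm in $L^2(\Lambda Q)$ is at most $C(\Lambda)|Q|^{-1/2}$. Since $F$ is bounded, it follows that
\begin{equation}\label{eq:Vosc}
V(x)\le C\Lambda^{-\alpha}+C(\Lambda)\osc(F;\Lambda Q)^{1/2}\qquad\text{for }x\in W_Q .
\end{equation}

Up to additive constants, $F$ and $|F|^2$ are bounded, compactly supported $W^{1/2,2}$ functions. Mollifying them shows that their Poisson integrals are their finite energy harmonic extensions. Thus $U$ and $V$ are bounded, belong to $W^{1,2}(D\cap B_5)$, and have traces $F$ and $0$ on $\partial D$. Moreover $\Delta V=-2|\nabla U|^2$.

\begin{theorem}[Uniform boundedness]\label{th:bound}
There are $K\ge2$ and $\delta_0>0$, depending only on $n,M,\cN$, such that the function $Z=|u-U|^2-KV$ satisfies, for every $q>1$,
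\[
\int_{D\cap B_1\cap\{Z>0\}}\big(|\nabla u|^2+|\nabla Z|^2\big)\le C(q)\big(1+G_{q,\delta_0}(\pi\circ f;T)\big).
\]
\end{theorem}

\begin{proof}
All integrals are taken over subsets of $D$. Put $z=u-U$. Then $|z|\le\diam\cM$, and both $z$ and $Z$ have zero trace on $\partial D\cap B_5$. The harmonic map equation gives $|\Delta u|\le C_0|\nabla u|^2$. Let $\kappa=1/(4C_0)$ and
\[
Y(r)=\int_{B_r\cap\{|z|>\kappa\}}|\nabla u|^2,\qquad
H(r)=\int_{B_r\cap\{Z>0\}}\big(|\nabla Z|^2+|\nabla u|^2+K|\nabla U|^2\big).
\]
Until the integer $K\ge2$ is fixed in Step 2, constants do not depend on it.

\textsc{Step 1 (the equation).}
In the sense of distributions, $\Delta Z$ is the integrable function
\[
\Delta Z=2|\nabla z|^2+2z\cdot\Delta u+2K|\nabla U|^2
\ge\tfrac12|\nabla u|^2+K|\nabla U|^2-C|\nabla u|^2\mathbf 1_{\{|z|>\kappa\}} .
\]
Here we used $2|\nabla z|^2\ge|\nabla u|^2-2|\nabla U|^2$.

For $1\le r<\rho\le4$, take a cutoff function $\zeta\in C_c^\infty(B_\rho)$ with $\zeta=1$ on $B_r$ and $|\Delta\zeta|\le C(\rho-r)^{-2}$. Let $\psi(t)=t_++\min\{t_+/\tau,1\}$ and $\Psi(t)=\int_0^t\psi$. The function $\zeta\psi(Z)$ is an admissible test function, and $\Psi(Z)$ extended by zero lies in $W^{1,2}(B_5)$. Hence
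\[
\int\zeta\psi'(Z)|\nabla Z|^2+\int\zeta\psi(Z)\Delta Z=\int\Psi(Z)\Delta\zeta .
\]
Since $Z\le(\diam\cM)^2$, the functions $\psi(Z)$ and $\Psi(Z)$ are bounded independently of $\tau$ and $K$. Letting $\tau\to0$, we obtain
\begin{equation}\label{eq:step1}
H(r)\le CY(\rho)+C(\rho-r)^{-2}.
\end{equation}

\textsc{Step 2 (minimality).}
Let $2\le r<\rho\le4$, $\lambda_i=2^{-i}\kappa$ and $\rho_i=r+i(\rho-r)/K$. For $i=1,\dots,K$, take a cutoff function $\zeta_i\in C_c^\infty(B_{\rho_i})$ with $\zeta_i=1$ on $B_{\rho_{i-1}}$ and $|\nabla\zeta_i|\le2K/(\rho-r)$. Set
\[
v_i=u-\zeta_i\min\big\{(|z|/\lambda_i-1)_+,1\big\}\,z .
\]
Then $B_r\cap\{|z|>\kappa\}\subset\{v_i\ne u\}\subset B_\rho\cap\{|z|>\lambda_K\}$. On $\{v_i\ne u\}$ we have
\[
|\nabla v_i|\le C\Big(|\nabla u|\mathbf 1_{E_i}+|\nabla U|+\frac K{\rho-r}\Big),\qquad
E_i=\{\lambda_i<|z|<2\lambda_i\}\cup(B_{\rho_i}\setminus B_{\rho_{i-1}}).
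\]
Each point belongs to at most two of the sets $E_i$. Applying \eqref{eq:qm} to each $v_i$ and summing,
\[
KY(r)\le C\int_{B_\rho\cap\{|z|>\lambda_K\}}\big(|\nabla u|^2+K|\nabla U|^2\big)+\frac{CK^3}{(\rho-r)^2}.
\]
If $|z|>\lambda_K$, then $Z>0$ or $V>\eps_0:=\lambda_K^2/K$. Therefore
\[
Y(r)\le\frac CKH(\rho)+CI+\frac{CK^2}{(\rho-r)^2},\qquad
I:=\int_{B_4\cap\{V>\eps_0\}}\big(|\nabla u|^2+|\nabla U|^2\big).
\]
Combine this with \eqref{eq:step1}, using the intermediate radius $(r+\rho)/2$, and fix $K$ large. We get
\[
Y(r)\le\tfrac12Y(\rho)+CI+C(\rho-r)^{-2}\qquad\text{for }2\le r<\rho\le4 .
\]
As $Y(4)<\infty$, the iteration lemma gives $Y(2)\le C(1+I)$. By \eqref{eq:step1}, $H(1)\le C(1+I)$.

\textsc{Step 3 (the set of large variance).}
It remains to estimate $I$. Fix $\Lambda$ so that the first term in \eqref{eq:Vosc} is at most $\eps_0/2$. The sets $W_Q$, with $Q$ dyadic, cover $D$. By \eqref{eq:cacc} and the gradient estimate for bounded harmonic functions, the cubes with $\Lambda\ell(Q)>1$ contribute at most $C$ to $I$ in total, and every other cube contributes at most $C\ell(Q)^{n-2}$.

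Suppose that $\Lambda\ell(Q)\le1$ and that $W_Q$ meets $B_4\cap\{V>\eps_0\}$. Then $\Lambda Q\subset(-6,6)^{n-1}$, and \eqref{eq:Vosc} bounds $\osc(f;\Lambda Q)$ from below by a positive constant. If $\delta_0$ is small, Lemma~\ref{la:lift} yields
\[
\ell(Q)^{n-2}\le CG_{1,\delta_0}(\pi\circ f;\Lambda Q).
\]
A pair $(x,y)\in T\times T$ lies in $\Lambda Q\times\Lambda Q$ for at most $C(1+|\log|x-y||)\le C(q)|x-y|^{1-q}$ of these cubes. Summing over them gives $I\le C(q)\big(1+G_{q,\delta_0}(\pi\circ f;T)\big)$.
\end{proof}

\subsection{Strong convergence}

\begin{theorem}[Convergence to constant boundary data]\label{th:conv}
Let $q>1$ and $\delta_k\to0$. Let $g_k\to g$ locally uniformly, where the $g_k$ are $M$-Lipschitz and $g_k(0)=0$. Let $u_k$ be minimizers in $D_{g_k}\cap B_R$ whose traces $f_k$ satisfy $G_{q,\delta_k}(\pi\circ f_k;T)\to0$. Then there are $c\in\cM$ and a subsequence such that
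\[
f_k\to c\ \text{ in }L^1(T),\qquad u_k\to u\ \text{ in }W^{1,2}_{loc}(D_g\cap B_R).
\]
Moreover, $u$ extended by $c$ outside $D_g$ belongs to $W^{1,2}(B_1)$.
\end{theorem}

\begin{proof}
Lemma~\ref{la:lift} gives $\osc(f_k;T)\to0$, and hence the first convergence. Theorem~\ref{th:interior}(2) gives the second. We may assume that $u_k$ and $\nabla u_k$ converge almost everywhere in $D_g\cap B_R$.

By the estimates for harmonic measure recalled above, $U_k\to c$ and $V_k\to0$ pointwise in $D_g$. So $Z_k\to|u-c|^2$ almost everywhere. Theorem~\ref{th:bound} and Fatou's lemma show that $\nabla u$ is square integrable on $D_g\cap B_1\cap\{u\ne c\}$. Since $\nabla u=0$ almost everywhere on $\{u=c\}$, we get $u\in W^{1,2}(D_g\cap B_1)$.

By the same theorem, the functions $(Z_k)_+$, extended by zero, are bounded in $W^{1,2}(B_1)$. Hence $|u-c|^2\mathbf 1_{D_g}\in W^{1,2}(B_1)$. It follows that $u$ has trace $c$ on $\partial D_g\cap B_1$.
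\end{proof}

\section{Boundary regularity for constant data on a Lipschitz graph}\label{s:constant}

Let $\cC$ be the class of triples $(g,c,u)$ such that $g$ is $M$-Lipschitz, $c\in\cM$, $u\in W^{1,2}_{loc}(\R^n,\cM)$, $u=c$ outside $D_g$, and $u$ is a minimizer in $D_g\cap B_r$ for every $r$. This class is invariant under translations and dilations.

For any minimizer $u$ in a box $\wh{3Q}$, with trace $f$, define the \emph{excess}
\[
X(Q)=\fint_{\wh{3Q}}\fint_{3Q}|u(x)-f(y)|^2\,dy\,dx .
\]
In the class $\cC$ it equals $\fint_{\wh{3Q}}|u-c|^2$.

\begin{theorem}[Boundary regularity]\label{th:const}
Let $(g,c,u)\in\cC$, let $Q$ be a unit cube and let $\eps>0$. Let $N_j$ be the number of dyadic subcubes $Q'\subset Q$ of side $2^{-j}$ with $X(Q')\ge\eps$. Then
\[
N_j\,2^{-j(n-3)}\longrightarrow0\qquad\text{as }j\to\infty .
\]
If $g$ is affine, then $N_j=0$ for large $j$.
\end{theorem}

The last statement follows from the theorem of Schoen and Uhlenbeck \cite{SU83}, by which a minimizer is continuous near every boundary point around which the boundary and the data are smooth. For the first statement we need four lemmas.

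\subsection{Compactness and decay}

\begin{lemma}\label{la:compact}
Every sequence $(g_k,c_k,u_k)\in\cC$ with $g_k(0)=0$ has a subsequence that converges to an element of $\cC$, with $u_k\to u$ strongly in $W^{1,2}_{loc}(\R^n)$.
\end{lemma}

\begin{proof}
In the class $\cC$, the map $u-\zeta(u-c)$ is admissible in \eqref{eq:qm} for any cutoff function $\zeta$. So \eqref{eq:cacc} with $a=c$ holds on every ball of $\R^n$. If $B_{2r}(x)\not\subset D_g$, then $u=c$ on a fixed fraction of $B_{4r}(x)$. If $B_{2r}(x)\subset D_g$, we may instead take for $a$ the mean of $u$. In both cases the Sobolev--Poincar\'e inequality gives a reverse H\"older inequality for $\nabla u$.

By Gehring's lemma \cite[Chapter V]{Gia}, the gradients $\nabla u_k$ are therefore bounded in $L^t_{loc}(\R^n)$ for some $t>2$. Together with Theorem~\ref{th:interior}(2), this gives strong convergence of a subsequence. The limit is minimizing by Corollary~\ref{co:approx}(2).
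\end{proof}

\begin{lemma}\label{la:decay}
There are $\theta\in\{\frac14,\frac18,\dots\}$ and $\eta>0$ such that the following holds in $\cC$. If $X(Q)\le\eta$, then $X(Q')\le\frac12X(Q)$ for every dyadic subcube $Q'\subset Q$ of side $\theta\ell(Q)$.
\end{lemma}

\begin{proof}
Normalize so that $Q$ is the unit cube centered at $0$ and $g(0)=0$. Suppose that $w$ is harmonic in $\wh{3Q}$, has zero trace on the graph, and satisfies $\fint_{\wh{3Q}}|w|^2\le1$. Then $|w|\le C(x_n-g(x'))^\alpha$ in $\wh{2Q}$. Choose $\theta$ so that this implies $\fint_{\wh{3Q'}}|w|^2\le\frac14$ for all the cubes $Q'$ in question.

If no $\eta$ works, there are a sequence in $\cC$ and a fixed $Q'$ with $X_k(Q)\to0$ and $X_k(Q')>\frac12X_k(Q)>0$. We may assume $g_k\to g$. By \eqref{eq:cacc} with $a=c_k$, the maps $w_k=(u_k-c_k)/X_k(Q)^{1/2}$ are locally bounded in $W^{1,2}$ on $\{x'\in\operatorname{int}3Q,\ x_n<g(x')+3\}$. Above the graph, $|\Delta w_k|\le C_0X_k(Q)^{1/2}|\nabla w_k|^2$. So a subsequence converges in $L^2_{loc}$ to a function $w$ as above. This contradicts $X_k(Q')>\frac12X_k(Q)$.
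\end{proof}

We call these subcubes the \emph{children} of $Q$, and write $\mathcal D_j(Q)$ for the $j$-th generation of descendants. Put
\[
A_Q=\{x:\ x'\in\overline Q,\ \theta\ell(Q)\le x_n-g(x')\le\ell(Q)\}.
\]
This set has distance at least $\ell(Q)/C$ from the boundary of $\wh{3Q}$, and $\fint_{\wh{3Q}}|u-f_{3Q}|^2\le X(Q)$. By Theorem~\ref{th:interior}(1) we can decrease $\eta$ so that, for \emph{every} minimizer in $\wh{3Q}$,
\begin{equation}\label{eq:smooth}
X(Q)\le\eta\quad\Longrightarrow\quad A_Q\cap\sing u=\emptyset\ \text{ and }\ |u-f_{3Q}|^2\le CX(Q)\text{ on }A_Q .
\end{equation}
The numbers $\theta$ and $\eta$ are fixed from now on.

\subsection{The normal derivative}

For $(g,c,u)\in\cC$ consider the first variation
\[
\cL_u(\xi)=\int_{\R^n}\nabla u\cdot\nabla\big(D\Pi(u)\xi\big)\,dx,\qquad \xi\in C_c^\infty(\R^n,\R^N).
\]
It vanishes identically if and only if $u$ is weakly harmonic in all of $\R^n$. Write $\xi_g(x')=\xi(x',g(x'))$.

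The next lemma is a nonlinear version of the Rellich estimate used by Jerison and Kenig \cite{JK}. We prove it by translating the map into the domain, a device used for convex problems by Savar\'e \cite{Sav}.

\begin{lemma}\label{la:rellich}
There is $h\in L^2_{loc}(\R^{n-1},\R^N)$ such that $\cL_u(\xi)=\int h\cdot\xi_g\,dx'$ for all $\xi$.
\end{lemma}

\begin{proof}
Fix $r>0$ and $\zeta\in C_c^\infty(B_{2r},[0,1])$ with $\zeta=1$ on $B_r$. Let $\xi$ be supported in $B_r$. For small $t>0$, put $u_t=\Pi(u+t\xi)$ and $\Phi_t(x)=x+t\zeta(x)e_n$. Then $\Phi_t$ is a diffeomorphism of $\R^n$, and $\Phi_t(D_g)=\{x_n>g(x')+t\zeta(x',g(x'))\}$. On $D_g$ define
\[
v_t(x)=\begin{cases}
u_t(\Phi_t^{-1}(x)) & \text{if }x\in\Phi_t(D_g),\\
\Pi\big(c+(x_n-g(x'))\,\xi_g(x')\big) & \text{if }x\in D_g\setminus\Phi_t(D_g).
\end{cases}
\]
The layer $D_g\setminus\Phi_t(D_g)$ has thickness exactly $t$ wherever $\xi_g\ne0$. So both formulas have trace $\Pi(c+t\xi_g)$ on the interface, and $v_t$ is a competitor for $u$ in $D_g\cap B_{2r}$.

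The energy of $v_t$ in the layer is at most $Ct\|\xi_g\|_{L^2}^2+O(t^3)$. Its energy in $\Phi_t(D_g)\cap B_{2r}$ is at most
\[
(1+C(r)t)\int_{B_{2r}}|\nabla u_t|^2=(1+C(r)t)\Big(\int_{B_{2r}}|\nabla u|^2+2t\cL_u(\xi)+O(t^2)\Big).
\]
Using minimality and letting $t\to0$, we find
\[
-2\cL_u(\xi)\le C(r)\int_{B_{2r}}|\nabla u|^2+C\|\xi_g\|_{L^2}^2 .
\]
Replace $\xi$ by $\lambda\xi$ and optimize over $\lambda\in\R$. This gives $|\cL_u(\xi)|\le C(r)\|\nabla u\|_{L^2(B_{2r})}\|\xi_g\|_{L^2}$, and the Riesz representation theorem finishes the proof.
\end{proof}

\begin{lemma}\label{la:cauchy}
For each $\eps>0$ there is $\Lambda\ge1$ such that, for every element of $\cC$ and every cube $Q$,
\[
X(Q)\ge\eps\quad\Longrightarrow\quad \ell(Q)^{n-3}\le\Lambda\int_{\Lambda Q}|h|^2\,dx' .
\]
\end{lemma}

\begin{proof}
Replacing $u$ by $u(r\,\cdot)$ replaces $h$ by $rh(r\,\cdot)$. So we may assume that $Q$ is the unit cube centered at $0$ and that $g(0)=0$. If the lemma fails, there is a sequence in $\cC$ with $X_k(Q)\ge\eps$ and $h_k\to0$ in $L^2_{loc}$. Lemma~\ref{la:compact} gives a limit $(g,c,u)\in\cC$ with $X(Q)\ge\eps$ and $\cL_u=0$. Thus $u$ is weakly harmonic in $\R^n$.

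By the Poincar\'e inequality on vertical segments, the mean of $X(Q')$ over $Q'\in\mathcal D_j(Q)$ is at most $C\theta^j\int_{\wh{3Q}}|\nabla u|^2$. Hence $X(Q')\le\eta$ for some cube $Q'$. Lemma~\ref{la:decay} gives $X(Q'')\le2^{-i}\eta$ for all $Q''\in\mathcal D_i(Q')$. By \eqref{eq:smooth}, $u$ is then continuous in
\[
O=\{x:\ x'\in\operatorname{int}Q',\ x_n<g(x')+\ell(Q')\}.
\]
A continuous weakly harmonic map is smooth \cite{Hel}, so $u$ is smooth in $O\cup(D_g\setminus\sing u)$. This open set is connected, because $\sing u$ has dimension at most $n-3$.

On this set $|\Delta u|\le C_0|\nabla u|^2$, and $u=c$ on the open part below the graph. Aronszajn's unique continuation theorem \cite{Aro} gives $u\equiv c$. This contradicts $X(Q)\ge\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:const}]
Let $E_j\subset2\Lambda Q$ be the union of the cubes $\Lambda Q'$, where $Q'$ runs over the $N_j$ cubes being counted. These enlarged cubes have bounded overlap, so Lemma~\ref{la:cauchy} gives
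\[
N_j2^{-j(n-3)}\le C(\eps)\int_{E_j}|h|^2 .
\]
In particular, the left-hand side is bounded. Hence $|E_j|\le C(\eps)N_j2^{-j(n-1)}\to0$, and so the right-hand side tends to zero.
\end{proof}

\section{The linear law for \texorpdfstring{$sp\ge2$}{sp >= 2}}\label{s:law}

Let $\Omega$ and $\gamma$ be as in Theorem~\ref{th:gap}, and put $q=(1+\gamma)/2\in(1,\gamma)$. Constants may now depend on $\Omega$ and $\gamma$.

We first fix charts. There are $M$ and $r_0$ with the following property. For each $z\in\partial\Omega$, in suitable coordinates centered at $z$, the set $\Omega\cap B_{Rr_0}(z)$ equals $D_g\cap B_{Rr_0}$ and lies in a box contained in $\Omega$. Here $g$ is $M$-Lipschitz, and it is $C^1$ if $\Omega$ is. Choose finitely many such points $z_i$, and cubes $P_i$ in the corresponding coordinates, so that $\wh{P_i}\subset B_{r_0/4}(z_i)$ and these boxes cover a collar $\{x\in\Omega: d(x)<t_0\}$.

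A minimizer $u\colon\Omega\to\cN$ has a lift in each chart. For $Q\subset P_i$, the excess $X(Q)$ refers to this lift. We call $Q$ \emph{active} if $X(Q)>\eta$. Reading $\vp$ in the chart, we call $Q$ \emph{$\delta$-good} if
\[
G_{q,\delta}(\vp;\delta^{-1}Q)\le\delta\,\ell(Q)^{n-1-q}.
\]

\subsection{Local case}

\begin{lemma}\label{la:local}
There are $\delta_1>0$ and $J\in\mathbb N$ such that the following holds for every minimizer, every choice of lifts, and every $\delta_1$-good cube $Q\subset P_i$ with $\ell(Q)\le\delta_1^2$.
\begin{enumerate}
\item If $Q$ is not active, then none of its children is active.
\item For some $j\in\{1,\dots,J\}$,
\[
\sum_{Q'\in\mathcal D_j(Q)\text{ active}}\ell(Q')^{n-1-\gamma}\le\tfrac12\,\ell(Q)^{n-1-\gamma}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that there are counterexamples with $\delta_1=1/k$ and $J=k$ for all large $k$. Translate and rescale them so that $Q$ is the unit cube centered at $0$ and $g_k(0)=0$. Along a subsequence $g_k\to g$, and $g$ is affine if $\Omega$ is $C^1$. The rescaled lifts $u_k$ are minimizers in $D_{g_k}\cap B_{R_k}$ with $R_k\to\infty$, and $G_{q,1/k}(\pi\circ f_k;kQ)\le1/k$.

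Apply Theorem~\ref{th:conv} at the scales $1,2,3,\dots$ and take a diagonal subsequence. By Corollary~\ref{co:approx}(2), the limit is an element $(g,c,u)$ of $\cC$. By dominated convergence, $X_k(Q')\to X(Q')$ for every cube $Q'$.

If $X_k(Q)\le\eta$ for infinitely many $k$, then $X(Q)\le\eta$. Lemma~\ref{la:decay} then gives $X(Q')\le\eta/2$ for all children $Q'$. So (1) holds for large $k$.

By Theorem~\ref{th:const} there is $j\ge1$ such that the sum of $\ell(Q')^{n-1-\gamma}$ over the cubes $Q'\in\mathcal D_j(Q)$ with $X(Q')\ge\eta/2$ is at most $\frac12$. Here we use that either $n-1-\gamma\ge n-3$ or $g$ is affine. For large $k$, these cubes include all the cubes of $\mathcal D_j(Q)$ that are active for $u_k$. So (2) also holds for large $k$, a contradiction.
\end{proof}

We may take $\delta_1$ so small that all the cubes $\delta_1^{-1}Q$ above lie in their charts. Divide each $P_i$ into congruent cubes $Q$, called \emph{roots}, so small that $\ell(Q)\le\delta_1^2$ and $\wh{3Q}\subset B_{r_0}(z_i)$. From now on we consider only roots and their descendants. The corresponding sets $A_Q$ cover a collar $\{x\in\Omega:d(x)<t_1\}$.

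\subsection{Small boundary data}

\begin{lemma}\label{la:small}
There is $\delta\in(0,\delta_1]$ with the following property. If $u$ is a minimizer with $G_{\gamma,\delta}(\vp;\partial\Omega)\le\delta$, then $u$ has no singular point in $\{d\ge t_1\}$, and the lifts can be chosen so that no root is active.
\end{lemma}

\begin{proof}
Let $u_k$ be minimizers with $G_{\gamma,1/k}(\vp_k;\partial\Omega)\le1/k$. It suffices to verify the conclusion along a subsequence. We may assume that $u_k\to u$ in $W^{1,2}_{loc}(\Omega)$. Theorem~\ref{th:conv} applies in each chart at scale $r_0$, so the traces of the lifts converge to constants $c_i\in\cM$.

The measure of $\{|\vp_k(x)-\vp_k(y)|>1/k\}\subset\partial\Omega\times\partial\Omega$ tends to zero. Hence $\pi(c_i)$ does not depend on $i$. After composing the lifts with deck transformations, we may assume that $c_i=c$ for all $i$.

If $\wh{P_i}$ meets $\wh{P_j}$, then $\wh{P_i}\subset B_{r_0}(z_j)$, and on $\wh{P_i}$ the two lifts of $u_k$ differ by a deck transformation. Both traces converge to $c$, so this transformation is the identity for large $k$. The lifts therefore fit together to a lift $\tilde u_k$ on $O=\bigcup_i\wh{P_i}$. By Theorem~\ref{th:conv}, the maps $\tilde u_k$ converge in $W^{1,2}_{loc}(O)$ to a map $\tilde u\in W^{1,2}(O)$ with trace $c$ on $\partial\Omega$.

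For $0<2t<t_0$, apply Lemma~\ref{la:proj} on $O$ to
\[
v=\tilde u_k-\min\{(d/t-1)_+,1\}(\tilde u_k-c),\qquad E=\{t<d<2t\}.
\]
Compose the result with $\pi$ and extend it by $\pi(c)$. This is a competitor for $u_k$, equal to $u_k$ on $\{d\le t\}$ and constant on $\{d\ge2t\}$. Comparing energies and letting $k\to\infty$, we get
\[
\int_{\{d>t\}}|\nabla u|^2\le C\int_E\big(|\nabla\tilde u|^2+t^{-2}|\tilde u-c|^2\big)\le C\int_{O\cap\{d<Ct\}}|\nabla\tilde u|^2 .
\]
The last step is the Poincar\'e inequality on vertical segments in each box. Letting $t\to0$ shows that $u$ is constant.

By Theorem~\ref{th:interior}(2), $u_k$ has no singular point in $\{d\ge t_1\}$ for large $k$. For each root $Q$, the limit of the lifts on $\wh{3Q}$ is constant and has trace $c$. Hence $X_k(Q)\to0$.
\end{proof}

\subsection{Global case}

\begin{proof}[Proof of Theorem~\ref{th:gap}]
Let $\delta$ be as in Lemma~\ref{la:small}. We call a cube \emph{good} if it is $\delta_1$-good, and \emph{bad} otherwise.

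We carry along an extra weight, which is needed in Section~\ref{s:stab}. Choose $\beta>0$ with $\theta^{-J\beta}\le\frac32$. For $\sigma\in(0,\infty]$ put
\[
b_\sigma(t)=\min\{1,(\sigma/t)^\beta\},\qquad w(Q)=\ell(Q)^{n-1-\gamma}\,b_\sigma(\ell(Q)).
\]
In Lemma~\ref{la:local}(2), the active cubes of $\mathcal D_j(Q)$ then have total weight at most $\frac34w(Q)$.

\textsc{Step 1 (bad cubes).}
A bad cube satisfies $w(Q)\le C\ell(Q)^{q-\gamma}b_\sigma(\ell(Q))\,G_{q,\delta}(\vp;\delta_1^{-1}Q)$. Two points $x,y$ both lie in $\delta_1^{-1}Q$ for a bounded number of cubes $Q$ in each generation, and only if $\ell(Q)\ge|x-y|/C$. Since $q<\gamma$, the sum of $\ell(Q)^{q-\gamma}b_\sigma(\ell(Q))$ over all these cubes is at most $C|x-y|^{q-\gamma}b_\sigma(|x-y|)$. The charts are bi-Lipschitz, so
\begin{equation}\label{eq:bad}
\sum_{Q\text{ bad}}w(Q)\le C\,G^\sigma(\vp),\qquad
G^\sigma(\vp):=\iint_{\substack{x,y\in\partial\Omega\\|\vp(x)-\vp(y)|>\delta}}\frac{b_\sigma(|x-y|)}{|x-y|^{n-1+\gamma}} .
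\end{equation}

\textsc{Step 2 (active cubes).}
If $Q$ is good and active, let $j(Q)$ be given by Lemma~\ref{la:local}(2). Otherwise let $j(Q)=1$. Mark all roots, and whenever $Q$ is marked, mark all cubes of $\mathcal D_{j(Q)}(Q)$.

Let $S$ be the total weight of the marked active cubes in the first $m$ generations; it is finite. The active cubes of $\mathcal D_{j(Q)}(Q)$ have total weight
\begin{itemize}
\item at most $Cw(Q)$ if $Q$ is bad,
\item at most $\frac34w(Q)$ if $Q$ is good and active,
\item zero if $Q$ is good and not active.
\end{itemize}
Therefore
\[
S\le\sum_{\text{active roots}}w(Q)+C\sum_{Q\text{ bad}}w(Q)+\tfrac34S .
\]
Absorb the last term and let $m\to\infty$. Every unmarked cube lies fewer than $J$ generations below a marked active cube. With \eqref{eq:bad} we conclude that
\begin{equation}\label{eq:active}
\sum_{Q\text{ active}}w(Q)\le C\sum_{\text{active roots}}w(Q)+C\,G^\sigma(\vp),
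\end{equation}
where $C$ does not depend on $\sigma$.

\textsc{Step 3 (covering the singular set).}
Take $\sigma=\infty$, so that $G^\sigma(\vp)=G:=G_{\gamma,\delta}(\vp;\partial\Omega)$. By \eqref{eq:smooth}, $\sing u$ is contained in the union of $\{d\ge t_1\}$ and the sets $A_Q$ with $Q$ active. Each $A_Q$ is covered by at most $C$ balls $B_{d(x)/4}(x)$ with $d(x)$ comparable to $\ell(Q)$. The set $\{d\ge t_1\}$ is covered by a fixed finite family of balls of the same form.

If $G\le\delta$, then by Lemma~\ref{la:small} the last family is not needed and no root is active. So \eqref{eq:active} gives \eqref{eq:cover}. If $G>\delta$, the roots and the last family contribute at most $C\le CG/\delta$, and \eqref{eq:cover} follows again.

Finally, $3r_i\le d\le5r_i$ on $B_{r_i}(x_i)$. Hence \eqref{eq:weighted} follows from \eqref{eq:cover} and Theorem~\ref{th:interior}(3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:linear} and Corollary~\ref{co:strata}]
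For the theorem, combine \eqref{eq:weighted} for $\gamma=2$ with Lemma~\ref{la:sob}. For the corollary, note that $S^k_\eps(u)\subset\sing u$. Use \eqref{eq:cover} with $\gamma=n-1-k$, apply Theorem~\ref{th:interior}(3) on each ball, and conclude by Lemma~\ref{la:sob}.
\end{proof}

\section{Stability of singularities for \texorpdfstring{$sp\ge2$}{sp >= 2}}\label{s:stab}

Here $\cN=\cM=\Sp^2$. Write $\mu_k=\cH^{n-3}\llcorner\sing u_k$ and $\mu=\cH^{n-3}\llcorner\sing u$, and let $\omega_{n-3}$ be the volume of the unit ball of $\R^{n-3}$.

The interior part of the argument is due to Mazowiecka, Mi\'skiewicz and Schikorra. The following statement combines \cite[Lemma 6.4, Proposition 6.6 and Lemma 6.7]{MMS19}, as in the proof of \cite[Theorem 6.1]{MMS19}; see also the published version \cite{MMS24}.

\begin{theorem}[\cite{MMS19,MMS24}]\label{th:MMSlocal}
Let $u_k\to u$ in $W^{1,2}(\Omega,\Sp^2)$ be minimizers. For $\mu$-almost every $x$, every $\eps>0$ and all sufficiently small $r$, the number $\mu(B_r(x))/(\omega_{n-3}r^{n-3})$ lies in $[1-\eps,1+\eps]$. The same holds for $\mu_k$ if $k$ is large, depending on $x$, $\eps$ and $r$.
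\end{theorem}

In \cite{MMS19,MMS24} the singular sets stay away from $\partial\Omega$. In our setting they may reach it, and we have to show that little measure lies near the boundary.

\begin{proof}[Proof of Theorem~\ref{th:stab}]
\textsc{Step 1 (convergence of the maps).}
Since $s>\frac12$ and $p\ge2$, the traces $\vp_k$ converge in $W^{1/2,2}(\partial\Omega)$. So the harmonic extensions $e_k$ of $\vp_k-\vp$ are uniformly bounded and tend to zero in $W^{1,2}(\Omega)$. Corollary~\ref{co:approx}(1), applied to $u+e_k$, gives competitors for $u_k$ that converge to $u$. Thus $\limsup\int|\nabla u_k|^2\le\int|\nabla u|^2$. Every weak limit of $u_k$ is then a minimizer with trace $\vp$, and equals $u$ by uniqueness. Hence $u_k\to u$ strongly in $W^{1,2}(\Omega)$.

\textsc{Step 2 (the interior).}
By Theorem~\ref{th:interior}(3), the measures $\mu_k$ are locally bounded in $\Omega$. Let $\nu$ be a weak-$*$ limit of a subsequence in $\Omega$. By Theorem~\ref{th:interior}(2) and (3), $\nu$ is carried by $\sing u$, and $\nu(B_r(x))\le Cr^{n-3}$ whenever $B_{4r}(x)\subset\Omega$. So $\nu\ll\mu$. Theorem~\ref{th:MMSlocal} and the differentiation theorem for measures give $d\nu/d\mu=1$. Hence $\int h\,d\mu_k\to\int h\,d\mu$ for all $h\in C_c(\Omega)$.

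\textsc{Step 3 (the boundary layer).}
Let $\gamma=2$ and $\sigma<t_1$. If $A_Q$ meets $\{d<\sigma\}$, then $\ell(Q)\le C\sigma$, and so $\ell(Q)^{n-3}\le Cw(Q)$. By \eqref{eq:smooth}, \eqref{eq:active} and Theorem~\ref{th:interior}(3),
\[
\mu_k(\{d<\sigma\})\le C\sigma^\beta+C\,G^\sigma(\vp_k),
\]
and likewise for $\mu$. We claim that $\sup_kG^\sigma(\vp_k)\to0$ as $\sigma\to0$.

For $s<1$, the integrand of $G^\sigma(\vp_k)$ is at most
\[
C\,b_\sigma(|x-y|)\,\frac{|\vp_k(x)-\vp_k(y)|^p}{|x-y|^{n-1+sp}} .
\]
The fractions converge in $L^1$, so they are uniformly integrable. Since $b_\sigma\to0$ pointwise, the claim follows.

For $s=1$ we may assume $p=2$. Let $\mathbf M$ be the maximal operator on $\partial\Omega$. Inequality \eqref{eq:pointwise} holds with $\Gamma_k=C(1+\mathbf M|\nabla\vp_k|)$, whether or not $\partial\Omega$ is connected. These functions converge in $L^2$, so the claim follows from \eqref{eq:maximal}.

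\textsc{Step 4 (conclusion).}
By Steps 2 and 3, $\int h\,d\mu_k\to\int h\,d\mu$ for every $h\in C(\overline\Omega)$. The functions with $|h|\le1$ and $|\nabla h|\le1$ form a compact subset of $C(\overline\Omega)$, so the convergence is uniform over them. That is, $d_W(\mu_k,\mu)\to0$.
\end{proof}

\section{Sharpness of the assumptions}

We prove the three parts of Theorem~\ref{th:sharp} in turn.

\subsection{The exponent}

For $n=3$ the failure for $sp<2$ is known \cite{MS,MMS24}. The same concentration phenomenon occurs in every dimension.

Let $\psi_\eps\colon\Sp^2\to\Sp^2$ be smooth, of degree one, constant outside a disc of radius $\eps$, and such that $|\nabla\psi_\eps|\le C/\eps$. For $(y,z)\in\partial B^n\subset\R^3\times\R^{n-3}$ put $\vp_\eps(y,z)=\psi_\eps(y/|y|)$. Then
\[
\int_{\partial B^n}|\nabla\vp_\eps|^t\le C\eps^{2-t}\qquad\text{for }1\le t\le2 .
\]
It follows that $[\vp_\eps]_{W^{s,p}}\to0$ if $sp<2$. For $p<2$, use $W^{1,p}\subset W^{s,p}$. For $p\ge2$, choose $\max\{1,sp\}<t<2$ and use
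\[
[\vp_\eps]^p_{W^{s,p}}\le2^{p-t}[\vp_\eps]^t_{W^{sp/t,t}}\le C\|\nabla\vp_\eps\|_{L^t}^t .
\]

Let $u$ be a minimizer with trace $\vp_\eps$, and let $|z_0|<1$. By \cite{SU83}, $u$ is continuous near the boundary of the three-dimensional slice $\{z=z_0\}$, and it has degree one on that boundary. So every such slice contains a singular point. Projecting onto $\R^{n-3}$ gives $\cH^{n-3}(\sing u)\ge\omega_{n-3}$ for all $\eps$. This proves (1).\qed

\subsection{Disconnected boundaries}

For large $j$, let $\Omega_j$ be the ball of radius $3$ in $\R^3$ with the closed balls $\overline B_{1/(4j)}(a)$ removed, where $a\in j^{-1}\Z^3$ and $1+1/j<|a|<2$. Prescribe the value $a/|a|$ on the boundary of the hole centered at $a$, and a fixed constant on the outer sphere. Let $u_j$ be a minimizer, extended by these constants into the holes.

By Lemma~\ref{la:proj} there is a finite energy map into $\Sp^2$ that equals $x/|x|$ for $|x|<5/2$ and takes the prescribed value on the outer sphere. Precompose it with a uniformly Lipschitz map that collapses each hole to its center and is the identity outside the balls $B_{1/(2j)}(a)$. This shows that the energies of $u_j$ are bounded.

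Let $u$ be a weak limit of a subsequence. The Poincar\'e inequality in the lattice cells shows that $u=x/|x|$ for $1<|x|<2$. By Theorem~\ref{th:interior}(2) and Corollary~\ref{co:approx}(2), $u$ is a minimizer in the unit ball. Its trace is the identity, so $u=x/|x|$ by \cite[Theorem 7.1]{BCL}. The subsequence therefore converges to $x/|x|$ uniformly on $\partial B_{1/2}$. For large $j$ the map $u_j$ has degree one on this sphere, and so it is singular. This proves (2).\qed

\subsection{A target with infinite fundamental group}\label{ss:torus}

\textsc{Step 1 (the target).}
For $0<a<\frac18$ let $\cY=\R^3\setminus\bigcup_{j\in\Z^3}B_a(j)$. Give $\cY$ a smooth periodic metric $\lambda^2|dy|^2$, where $1\le\lambda\le2$, $\lambda=1$ outside the balls $B_{2a}(j)$, and $\lambda=2a/|y-j|$ near $\partial B_a(j)$. This metric is cylindrical near $\partial\cY$. So the double $\cN$ of $\cY/\Z^3$ is a smooth closed Riemannian manifold, diffeomorphic to $\mathbb T^3\#\mathbb T^3$.

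Folding $\cN$ onto $\cY/\Z^3$ does not increase energy. Hence every smooth map $\partial B^3\to\cY/\Z^3$ is the trace of a minimizer $B^3\to\cN$ with values in $\cY/\Z^3$.

\textsc{Step 2 (tangent maps have bounded energy).}
A tangent map of such a minimizer is a minimizing $0$-homogeneous map, smooth away from the origin \cite{SU82,Sim}. Its restriction to the sphere lifts to a map $\phi\colon\Sp^2\to\cY$, and its energy in $B^3$ is $e=\int_{\Sp^2}\lambda(\phi)^2|\nabla\phi|^2$.

Let $U\colon B^3\to\R^3$ be the Euclidean harmonic extension of $\phi$. Expanding in spherical harmonics gives
\[
\int_{B^3}|\nabla U|^2\le\frac e2,\qquad\int_{\Sp^2}|\partial_\nu U|^2\le e .
\]
For $b\in B_{a/2}$, let $P_b$ be the identity on $\cY$, and on $B_a(j)$ the radial projection from $j+b$ onto $\partial B_a(j)$. In $B_a(j)$ we have $|\nabla P_b(y)|\le Ca/|y-j-b|$. So the mean of $|\nabla P_b(y)|^2$ over $b$ is bounded independently of $y$ and $a$. Comparing the tangent map with $P_b\circ U$ and averaging over $b$, we get
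\[
e\le\int_{B^3}|\nabla U|^2+C\sum_{i=1}^3\int_{\{\dist(U_i,\Z)<2a\}}|\nabla U_i|^2 ,
\]
with an absolute constant $C$.

The indicator function of $\{t:\dist(t,\Z)<2a\}$ has a primitive $4at+\vartheta(t)$ with $|\vartheta|\le1$. Since $U_i$ is harmonic,
\[
\int_{\{\dist(U_i,\Z)<2a\}}|\nabla U_i|^2=4a\int_{B^3}|\nabla U_i|^2+\int_{\Sp^2}\vartheta(U_i)\,\partial_\nu U_i .
\]
Hence $e\le\frac12(1+Ca)e+C\sqrt e$. We fix $a$ with $Ca\le\frac12$, and conclude that $e\le C$.

The winding number $\deg(\phi,y)$ is constant on each ball $B_a(j)$. The isoperimetric inequality gives $\int_{\R^3}|\deg(\phi,y)|^{3/2}\,dy\le Ce^{3/2}$. So $\phi$ has nonzero winding number around at most $C_*$ lattice points, where $C_*$ does not depend on the tangent map.

\textsc{Step 3 (counting singular points).}
Let $\psi_k\colon\Sp^2\to\cY$ be a smooth, uniformly close approximation of $x\mapsto(k+\frac12)x/|x|_\infty$ with $|\nabla\psi_k|\le Ck$. It winds once around each of $(2k+1)^3$ lattice points. Let $v_k\colon B^3\to\cY/\Z^3\subset\cN$ be a minimizer whose trace is the projection of $\psi_k$. Comparison with the homogeneous extension gives $\int_{B^3}|\nabla v_k|^2\le Ck^2$.

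By \cite{SU82,SU83}, $v_k$ is continuous on $\overline{B^3}$ outside finitely many interior points. The complement of these points is simply connected, so $v_k$ lifts there to a map into $\cY$ with boundary values $\psi_k$. Around each singular point choose a small sphere on which this lift is uniformly close to the lift of a tangent map. By Step 2, the image of this sphere winds around at most $C_*$ lattice points.

The winding number of $\psi_k$ around a lattice point is the sum of the winding numbers on the small spheres. Therefore
\[
(2k+1)^3\le C_*\,\#\sing v_k .
\]
This proves (3) for $n=3$.

For $n\ge4$, put $u_k(y,z)=v_k(y)$ on $\Omega=B^3\times B^{n-3}$. Comparing energies on the slices $\{z=\text{const}\}$ shows that $u_k$ is a minimizer. Its singular set is $\sing v_k\times B^{n-3}$, and its trace satisfies
\[
\int_{\partial\Omega}|\nabla\vp_k|^2\le C\int_{\Sp^2}|\nabla\psi_k|^2+C\int_{B^3}|\nabla v_k|^2\le Ck^2 .
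\]
This completes the proof of Theorem~\ref{th:sharp}.\qed

\end{document}
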